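\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs,enumitem}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\one{{\bf 1}}
\def\sM{\mathscr M}\def\sN{\mathscr N}\def\sH{\mathscr H}\def\sD{\mathscr D}
\def\sV{\mathscr V}\def\sW{\mathscr W}\def\sE{\mathscr E}\def\sF{\mathscr F}
\def\sK{\mathscr K}\def\sL{\mathscr L}\def\sA{\mathscr A}\def\sC{\mathscr C}
\def\sS{\mathscr S}\def\sO{\mathscr O}\def\sG{\mathscr G}
\def\M{\mathsf M}\def\T{\mathsf T}\def\LL{\mathbb L}\def\hG{\widehat G}
\def\rg{{\rm R}\Gamma}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Spd}{Spd}\DeclareMathOperator{\Sh}{Sh}
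\DeclareMathOperator{\Eis}{Eis}\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\colim}{colim}\DeclareMathOperator{\RigDA}{RigDA}
\def\hk{{\rm HK}}\def\dr{{\rm dR}}\def\mot{{\rm mot}}

\begin{document}
\title[On the cohomology of local Shimura varieties]{On Hyodo-Kato and $\ell$-adic cohomology of local Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the compactly supported Hyodo-Kato and $\ell$-adic cohomologies of any tower of local Shimura varieties are isomorphic after extension of scalars. The isomorphism holds in each degree, involves no semisimplification, and respects the actions of both $p$-adic groups and of the Weil-Deligne group. In particular, each $\ell$-adic cohomology group is independent of $\ell$. The main step is a rigidity theorem for the numerical motives of the Bernstein components of the tower.
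\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Dual towers of basic local Shimura varieties have the same limit, hence the same compactly supported $\ell$-adic cohomology. Dospinescu and Nizio{\l} \cite[Th. 1.1, Th. 1.2]{DN} showed that compactly supported de Rham and Hyodo-Kato cohomologies flip-flop in the same way, and deduced their admissibility for the Drinfeld tower. This suggests that the $p$-adic and $\ell$-adic theories produce the same representations. For the supercuspidal part of the Drinfeld tower in dimension $1$, this is a result of \cite{CDN}. We prove it for the whole cohomology of every local Shimura variety.

\subsection{Motivation and strategy}
Let $(G,[b],\{\mu\})$ be a local Shimura datum over $\Q_p$, not necessarily basic, with reflex field $E$. The associated tower $(\Sh_K)_K$ of smooth, partially proper spaces over $\breve E$ has a Weil descent datum and an action of $G(\Q_p)\times G_b(\Q_p)$, see \cite{SW}. Let $C=\widehat{\overline\Q}_p$, $k=\overline{\bf F}_p$, and $\breve C=W(k)[1/p]$. Let $\Lambda$ be the field of complex numbers, and fix embeddings of $C$ and of each $\Q_\ell$ into $\Lambda$. Set
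$$
H^i_p:=\colim_KH^i_{\hk,c}(\Sh_{K,C})\otimes_{\breve C}\Lambda,\qquad
H^i_\ell:=\colim_KH^i_c(\Sh_{K,C},\Q_\ell)\otimes_{\Q_\ell}\Lambda\quad(\ell\ne p).
$$
These are representations of the Weil-Deligne group ${\rm WD}_E$. For $\ell\neq p$ we use Grothendieck's recipe. For $\ell=p$ we use Fontaine's: an element $w\in W_E$ inducing $\varphi^n$ on $\breve C$ acts by $w\varphi^{-n}$, and $N$ is the Hyodo-Kato monodromy.

\begin{theorem}{\rm(Hyodo-Kato versus $\ell$-adic cohomology)}\label{main}
For every local Shimura datum, every $i\geq0$, and every $\ell\neq p$, there is an isomorphism
$$H^i_p\simeq H^i_\ell$$
of representations of $G(\Q_p)\times G_b(\Q_p)\times{\rm WD}_E$. In particular, $H^i_\ell$ is independent of $\ell$ and of the chosen embeddings.
\end{theorem}

\begin{corollary}\label{cor}
\begin{enumerate}[leftmargin=*]
\item As representations of $G(\Q_p)\times G_b(\Q_p)$, we have $\colim_KH^i_{\dr,c}(\Sh_{K,C})\otimes_C\Lambda\simeq H^i_\ell$.
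\item The smooth $G_b(\Q_p)$-representations $H^i_{\dr,c}(\Sh_{K,C})$ and $H^i_{\hk,c}(\Sh_{K,C})$ are finitely generated.
\item If $b$ is basic, the compactly supported Hyodo-Kato cohomologies of the tower and of its dual are canonically and equivariantly isomorphic as $(\varphi,N,{\rm Gal}_{\breve E})$-modules over $\breve C$.
\end{enumerate}
\end{corollary}
Thus the representations that flip-flop in \cite{DN} are the $\ell$-adic ones. For the Lubin-Tate tower, claims (2) and (3) give the purely local proof of admissibility asked for in the introduction of \cite{DN}.

All the $H^i_\ell$ are realizations of one motive $\M_\infty$ over $k$, the nearby cycles of the tower. This alone controls only Euler characteristics. The differentials of the weight spectral sequence are algebraic correspondences, and their ranks are not known to be independent of $\ell$, because homological and numerical equivalence are not known to agree. We show that $\M_\infty$ is built from motives for which they do agree.

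\subsection{The basic rigidity result}
Let $\mathbb H$ be the Tannakian group of numerical motives over $k$, let $\mathbb T\subset\mathbb H$ be a maximal pro-torus, and let $\tau$ be the character given by the Tate motive. Set $\Xi:=X^*(\mathbb T)_\Q/\Q\tau$.

\begin{theorem}{\rm(Rigidity)}\label{rigid}
Let $s,s'$ be Bernstein components of $G(\Q_p)$ and $G_b(\Q_p)$. All weights of $\mathbb T$ on the numerical realization of the $(s,s')$-component of $\M_\infty$ have the same image in $\Xi$.
\end{theorem}

We prove this on $\Bun_G$, by induction on Levi subgroups, using the motivic sheaves of Scholze \cite{S1}, \cite{S2}. For Eisenstein series (Section \ref{eis}), we study a minimal counterexample through a Chern class that has to act both by zero and by a nonzero integer. For the remaining blocks (Section \ref{cusp}), we use a commutation relation between Chern classes and Hecke operators. No case of the local Langlands correspondence is used.

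The isomorphism in Theorem \ref{main} depends on choices. It concerns cohomology groups; we make no claim about the complexes or the Hodge filtration.

\begin{remark}({\rm Related work.})
\begin{enumerate}[leftmargin=*]
\item Functorial flip-flopping is also accessible by the methods of \cite{DR} and \cite{ABLRS}, as noted in \cite{DN}. Corollary \ref{cor}(3) is a by-product of the motivic formalism; the new point is Theorem \ref{main}.
\item For quasi-compact rigid spaces and $\ell\neq p$, alternating sums of traces of Weil elements are independent of $\ell$ by Mieda \cite{Mie} and Wu \cite{Wu}. Scholze \cite{S2} proved that Fargues-Scholze parameters are independent of $\ell$, and pointed out that his formalism should cover $\ell=p$. These results do not determine the individual cohomology groups.
\item We borrow several ideas. The filtration in Lemma \ref{kernels} goes back to \cite{BG}, and to \cite{Ham} on the Fargues-Fontaine curve. The division into Eisenstein and cuspidal parts follows \cite{HHS}. The Lefschetz operator on the Lubin-Tate tower is due to Dat \cite{Dat}. Lemma \ref{comm} is an analog of the defining relation of graded Hecke algebras \cite{Lus}, and of relations for tautological classes over function fields \cite{FYZ}. Proposition \ref{change} is in the spirit of Andr\'e-Kahn and O'Sullivan \cite{AK}.
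\end{enumerate}
\end{remark}

\noindent{\bf Notation and conventions.} Groups are connected reductive over $\Q_p$ unless they are parabolic or unipotent subgroups of such. We call $G$ \emph{of minuscule type} if it has no simple factor of type $G_2$, $F_4$, or $E_8$. This property passes to Levi subgroups. All $v$-stacks are over $k$, and $X_S$ is the Fargues-Fontaine curve over $S$. For $J=G(\Q_p)$, we write $J^1$ for the subgroup generated by the compact subgroups. For Bernstein theory we refer to \cite{Ren}.

\section{Preliminaries}
This section collects the facts we use about motives and about sheaves on $\Bun_G$.

\subsection{Motives over $k$}\label{motives}
Let $\sM$ be the $\infty$-category of Voevodsky motives over $k$ with coefficients in $\Lambda$. For each prime $\ell$, let $r_\ell:\sM\to D(\Lambda)$ be the covariant $\ell$-adic realization (rigid, if $\ell=p$), and fix a trivialization of $r_\ell(\one(1))$. Let $\sH_\ell$ be the category of pure motives modulo the kernel of $r_\ell$, and let $\sN$ be the category of numerical motives.

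The K\"unneth projectors are polynomials in Frobenius independent of $\ell$ by \cite{KM}, so these categories are graded by \emph{degree}. By \cite{Jan}, $\sN$ is semisimple, and the kernel of $\End_{\sH_\ell}(\M)\to\End_\sN(\M)$ is the radical of this finite-dimensional algebra. After the usual change of signs, $\sN=\Rep(\mathbb H)$ with $\mathbb H$ pro-reductive over $\Lambda$. The weight complex \cite{Bon}, \cite{Aok} gives colimit-preserving symmetric monoidal functors
$$
\sM\xrightarrow{\ {\rm wc}_\ell\ }\Ind K^b(\sH_\ell)\longrightarrow\Ind K^b(\sN)\simeq D(\Rep\mathbb H).
$$
The composite does not depend on $\ell$, and we call it the \emph{numerical realization}. A motive has \emph{class} $\theta\in\Xi$ if all weights of $\mathbb T$ on its numerical realization map to $\theta$.

Let $\sV$ be the derived category of $\Q$-graded $\Lambda$-vector spaces. We call this extra grading the \emph{charge}, and we say \emph{neutral} for ``of charge $0$''. A linear form $\lambda:\Xi\to\Q$ defines a symmetric monoidal functor $r_\lambda:\sM\to\sV$, under which $\one(1)$ becomes trivial.

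\subsection{Motivic sheaves on $\Bun_G$}
We use the six-functor formalism $D_\mot$ of \cite{S1}, \cite{S2}, with coefficients in $\Lambda$. We quote the following from \cite{S1} and \cite[Sec. 2--6]{S2}.
\begin{enumerate}[leftmargin=*,label=(S\arabic*)]
\item We have $D_\mot(\Spd k)=\sM$. Positive and negative Banach-Colmez spaces are smooth. The stack $\Div^1$ is proper and smooth of dimension one.
\item The category $D_\mot(\Spd C)$ consists of pairs $(\M,N:\M\to\M(-1))$ with $\M\in\sM$ and $N$ locally nilpotent; we write $\Psi$ for the functor that forgets $N$. The category $D_\mot(\Div^1)$ consists of representations of the Weil-Deligne group with coefficients in $\sM$. The exterior product is fully faithful for $\Div^1\times\Div^1$, and is an equivalence when one factor is $\Bun_G$.
\item For a stratum $i_b:\Bun^b_G\to\Bun_G$, the category $D_\mot(\Bun_G^b)$ consists of smooth $G_b(\Q_p)$-representations in $\sM$. Compact objects of $D_\mot(\Bun_G)$ have compact restrictions to the strata. The compact objects on a stratum are generated by compact inductions of compact motives from open pro-$p$ subgroups.
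\item The geometric Satake equivalence holds for mixed Tate sheaves on the local Hecke stack, compatibly with fusion and constant terms. Hecke operators preserve compact objects. Call \emph{Tate kernels} the objects of the thick subcategory generated by the Satake sheaves $\sS_V$ twisted by dualizable mixed Tate sheaves on $\Div^1$. They include the extensions by zero of constant sheaves on Schubert cells, and they are stable under inversion and under constant terms.
\end{enumerate}

Fix $\lambda$, and set $\sD(S):=D_\mot(S)\otimes_{\sM,r_\lambda}\sV$ and $\sD_G:=\sD(\Bun_G)$. The functors $f^*,f_!,\otimes$ extend to $\sD$, with base change and excision. Since $\sM$ is rigid, $\sV$ is dualizable over $\sM$, so this base change also preserves full faithfulness. Let $\sW$ be the derived category of Weil-Deligne representations of $\Q_p$ over $\Lambda$. Then $\sD(\Bun_G\times\Div^1)=\sD_G\otimes\sW$. A Tate kernel $\sK$ gives a Hecke operator $\T^x_\sK:\sD_G\to\sD_G\otimes\sW$ with leg $x$. We drop $x$ when we forget the Weil-Deligne action. The operators $\T_V$ define an action of $\Rep\hG$ on $\sD_G$.

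\begin{lemma}\label{unip}
Let $\sF$ be a vector bundle on $X_S$, and let $f:Y\to S$ be a torsor under the stack of $\sF$-torsors. Then $f_!\one$ is invertible and depends only on $\sF$. For $S=\Bun_G$, its restrictions to the strata are neutral shifts of unramified characters.
\end{lemma}
\begin{proof}
Locally, $\sF$ is a quotient of one bundle with negative slopes by another, so $Y$ is a quotient of negative Banach-Colmez spaces. Geometrically, these are iterated extensions of affine lines and of quotients of affine lines by $p$-adic vector spaces. Hence $f$ is smooth, $f_!f^!\one=\one$, and the stalks of $f^!\one$ are shifted Tate twists. As for any torsor, $f^!\one$ is pulled back from the fiber at the origin of the dualizing sheaf of the group. The characters on the strata are $\Z[1/p]^\times$-valued. They can therefore be computed with torsion coefficients, where they equal $|\det|^{\pm1}$ by \cite[Prop. 2.4]{HI}.
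\end{proof}

\subsubsection{Blocks and normalizations}
A \emph{block} $s$ of $\Bun_G$ is a Bernstein component of one of the groups $G_b(\Q_p)$, and $s^\vee$ is its contragredient. We write $A_s$ for the $s$-component of $i_b^*A$. We write $\Pi_s$ for Bernstein's projective generator, extended by zero to $\Bun_G$. Set $\langle A,B\rangle:=\rg_c(\Bun_G,A\otimes B)\in\sV$. By Lemma \ref{unip}, $\langle\Pi_s,A\rangle$ is, up to a shift and an unramified twist, the coinvariants of $\Pi_s\otimes i_b^*A$. So
\begin{equation}\label{pair}
\langle\Pi_s,A\rangle\text{ and }A_{s^\vee}\text{ have the same set of charges.}
\end{equation}
The transpose of a Hecke operator for this pairing is a Hecke operator.

A \emph{normalization} is a $\Q$-valued function $n$ on the blocks. Given $n$, let $\sD^0_G\subset\sD_G$ consist of the objects $A$ such that each $A_s$ has charge $n(s)$. It is generated under colimits and shifts by the $\Pi_s$ placed in charge $n(s)$. We call $n$ \emph{Hecke stable} if all $\T_V$ preserve $\sD^0_G$. In that case $\T^x_\sK(\sD_G^0)\subset\sD^0_G\otimes\sW$ for all Tate kernels $\sK$.

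\subsection{Chern classes}
Let $\LL$ be the Tate twist on $\Div^1$ defined by the multiplicative group of the untilt. Thus $\LL[1]$ is $\mathbb G_m^\sharp/(1+\sO_{<1})$, tensored with $\Lambda$. A line bundle $\sL$ on the untilt has a class $c_1(\sL):\one\to\LL[2]$. Let $\kappa\in H^1(\Div^1,\LL)$ be the class of $p$, and let $u\in H^1(\Div^1,\one)$ be the class of the $\Z$-cover $\Spd\breve\Q_p$. In $\sW$, the class $u$ is dual to Frobenius, $\kappa$ is dual to $N$, and $u\kappa$ is a basis of $H^2(\Div^1,\LL)$. This basis defines a trace $\rg(\Div^1,\LL[2])\to\one$.

\begin{lemma}\label{chern}
\begin{enumerate}[leftmargin=*]
\item If $\sL$ is a line bundle of degree $d$ on $X_S$, the trace along $y\in\Div^1$ of $c_1(\sL|_y)$ is $\pm d\in\End(\one_S)$.
\item On $\Div^1_x\times\Div^1_y$, the class $[\Delta]:=c_1(\sO(x)|_y)$ equals $\pm(u_y\pm u_x)\kappa_y$.
\end{enumerate}
\end{lemma}
\begin{proof}
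The bundle $\sO(1)|_y$ is trivial on $\Spd\breve\Q_p$, with descent datum $p^{\pm1}$. The bundle $\sL$ is the twist of $\sO(d)$ by a $\Q_p^\times$-torsor on $S$; let $v\in H^1(S,\Z)$ be its valuation. The image of $\Z_p^\times$ in $\mathbb G_m/(1+\sO_{<1})$ is finite, so $c_1(\sL|_y)=\pm(du_y\pm v)\kappa_y$. This gives (1). For $\sL=\sO(x)$, the torsor is the Lubin-Tate torsor \cite[II.2]{FS}, so $v=\pm u_x$.
\end{proof}

\subsection{Parabolic reductions}
For a parabolic subgroup $P$ with Levi quotient $M$, consider $\Bun_G\xleftarrow{\mathfrak p}\Bun_P\xrightarrow{\mathfrak q}\Bun_M$. Set $\Eis_P=\mathfrak p_!\mathfrak q^*$ and $\CT_P=\mathfrak q_!\mathfrak p^*$. Then $\langle\Eis_PA,B\rangle=\langle A,\CT_PB\rangle$.

\begin{lemma}\label{sat}
Let $f:\sF\to\sG$ be a map of vector bundles on $X_S$ with the same generic rank on all geometric fibers. Let $d(s)$ be the degree of the saturation of the image of $f_s$. Then $\{d\le j\}$ is open, and over $\{d=j\}$ the saturations form a subbundle. If the slopes of the $\sF_s$ are uniformly bounded below, so is $d$.
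\end{lemma}
\begin{proof}
The last claim is clear. For the others, exterior powers reduce us to generic rank one. Working locally on $S$, we may then replace $\sF$ by a line bundle. The locus of $(s,D)\in S\times\Div^j$ where $f_s$ vanishes on $D$ is closed, hence proper over $S$. Its image is the locus where $f_s$ has at least $j$ zeros. Where there are exactly $j$ zeros, this proper map is bijective on geometric points, hence an isomorphism. There we divide $f$ by $D$.
\end{proof}

\begin{lemma}\label{kernels}
Let $\sK$ be a Tate kernel for $G$, and let $\T^x_{\sK,P}$ be the operator on $\Bun_P$ defined by its pullback to the Hecke stack of $P$. There are Tate kernels $\sK',\sK''$ for $M$ such that
$$\T^x_{\sK,P}\,\mathfrak q^*\simeq\mathfrak q^*\T^x_{\sK'},\qquad\mathfrak q_!\T^x_{\sK,P}\simeq\T^x_{\sK''}\mathfrak q_!.$$
The first formula persists if $M$ is replaced by one of its parabolic subgroups and $P$ by the preimage of that subgroup. Moreover, $\T^x_\sK\Eis_PA$ has a finite filtration with associated graded $\Eis_P\T^x_{\sK'}A$.
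\end{lemma}
\begin{proof}
Fix one of the two $P$-bundles and integrate $\sK$ along the fibers of ${\rm Gr}_P\to{\rm Gr}_M$. The result is a sheaf on $L^+P\backslash{\rm Gr}_M$. It descends to $L^+M\backslash{\rm Gr}_M$, because the kernel of $L^+P\to L^+M$ is pro-unipotent and acts trivially. Up to inversion it is a constant term, hence a Tate kernel. The formulas follow by base change and the projection formula. For the last claim, a $P$-reduction passes through a modification away from $x$. Stratify by the change in its degree and apply Lemma \ref{sat}.
\end{proof}

Suppose that $P$ is proper and that $M$ contains a maximal torus $T$. Let $\chi$ and $\nu$ be the sums of the roots and of the coroots in the unipotent radical of $P$, and set $m=\langle\chi,\nu\rangle>0$. Let $Q$ be a parabolic subgroup with Levi subgroup $T\subset L\subset M$; we allow $Q=P$. The \emph{degree} of a $Q$-bundle $\sE_Q$ will mean $\deg\chi(\sE_Q)$.

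A modification $\sE$ of $\sE'$ of type $\nu$ at $x$ determines a $P$-reduction $F$ of the fiber $\sE'|_x$. If $\sE'_Q$ is a reduction of $\sE'$ and $\sE_Q$ is the induced reduction of $\sE$, then
\begin{equation}\label{extreme}
\deg\sE_Q\le\deg\sE'_Q+m.
\end{equation}
Indeed, $\nu$ is the only point of the convex hull of its Weyl orbit at which $\chi$ is maximal. By \cite[Lemme 5.2]{NP}, equality holds exactly on the orbit $L^+Q\cdot t^\nu$. In that case $F$ and $\sE'_Q|_x$ come from a common $(P\cap Q)$-reduction. For $Q=P$ this orbit is a single point, at which $F=\sE'_P|_x$ and $\sE_M=\sE'_M(\nu x)$.

\section{Comparison theorems}
We first compare the realizations of a motive that has a single class. We then express the groups $H^i_\ell$ as such realizations.

\subsection{Change of realization}
Call $\M\in\sM$ \emph{of finite type} if it lies in the thick subcategory generated by arbitrary direct sums of copies of one Chow motive. Let $\sM_\theta$ be the subcategory generated under colimits by the motives of finite type and class $\theta$.

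\begin{proposition}\label{change}
On $\sM_\theta$, the functors $H^*r_\ell$, for all primes $\ell$, are isomorphic, compatibly with Tate twists.
\end{proposition}
\begin{proof}
Let $\sH_{\ell,\theta}$ and $\sN_\theta$ be the categories of pure motives of class $\theta$. We first show that $\sH_{\ell,\theta}\to\sN_\theta$ is an equivalence. It is full, and it is essentially surjective because idempotents lift.

For faithfulness, take $\M_1,\M_2$ of class $\theta$ and of the same degree, and set $\M=\M_1\otimes\M_2^\vee$. The weights of $\mathbb T$ on $\M$ are multiples of $\tau$ of degree zero, hence vanish. So $\mathbb H$ acts on $\M$ through a finite group. By invariant theory, there are $n$ and maps $g_j:\one\to\Sym^{d_j}\M$ in $\sN$, with $d_j>0$, such that the multiplication map
$$\textstyle\bigoplus_j\Sym^{n-d_j}\M\to\Sym^n\M$$
is split surjective. Lift the $g_j$ to $\sH_\ell$. The map stays split surjective, since the kernel of $\sH_\ell\to\sN$ is the radical. If $f:\M\to\one$ is numerically trivial, the scalars $\Sym^{d_j}(f)\circ g_j$ vanish. Hence $\Sym^nf=0$, and so $r_\ell(f)=0$.

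Next, let $\M$ be of finite type and class $\theta$. Then ${\rm wc}_\ell(\M)$ is a bounded complex of modules over the endomorphism algebra of one object of $\sH_\ell$. Reducing its minimal projective resolution modulo the radical gives the numerical realization, with zero differentials. So the terms of this resolution have class $\theta$. Therefore ${\rm wc}_\ell$ maps $\sM_\theta$ into the full subcategory $\Ind K^b(\sH_{\ell,\theta})\simeq\Ind K^b(\sN_\theta)$, and there it agrees with the numerical realization.

For compact motives, the weight spectral sequence degenerates at $E_2$, and Frobenius weights split the weight filtration functorially. Passing to colimits, we see that $H^*r_\ell(\M)$ is functorially the cohomology of the termwise realization of ${\rm wc}_\ell(\M)$. It remains to compare the additive functors $r_\ell$ on the semisimple category $\sN_\theta$. The degree and the dimension of the realization of a simple object do not depend on $\ell$. Tate twists act freely on the simple objects, so it suffices to choose one linear isomorphism for each orbit.
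\end{proof}

\subsection{Rigid analytic motives}
In this subsection the motives have rational coefficients until we extend scalars. Let $\xi:\sM\to\RigDA(C)$ be the functor sending the special fiber of a smooth formal $\sO_C$-scheme to its generic fiber. By \cite{AGV} and \cite{BGV}, $\RigDA(C)$ has the same description by pairs $(\M,N)$ as in (S2), with $\xi(\M)=(\M,0)$. The following lemma is presumably known to experts.

\begin{lemma}\label{alpha}
There is a monoidal equivalence $\RigDA(C)\simeq D_\mot(\Spd C)$ that is compatible with $\Psi$ and with the automorphisms of $C$. For $f:X\to{\rm Spa}\,C$ smooth and partially proper, it sends the motive of $X$ to $f_!f^!\one$.
\end{lemma}
\begin{proof}
On quasi-compact smooth spaces, the functor $U\mapsto f_{U*}\one$ satisfies \'etale descent, ball invariance, and the K\"unneth formula, and it inverts the Tate object. Dualizing, we get a monoidal functor $\alpha:\RigDA(C)\to D_\mot(\Spd C)$. Exhaust $X$ by strictly increasing quasi-compact opens $U_j$. Verdier duality gives $f_!f^!\one=\colim_j(f_{U_j*}\one)^\vee$, which proves the last claim.

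Let $\mathfrak X$ be smooth over $\sO_C$. Both $\mathfrak X_\eta$ and $(\mathfrak X_k\times_k{\rm Spf}\,\sO_{C^\flat})_\eta$ map to the sheaf associated to $R\mapsto\mathfrak X_k(R^\circ/R^{\circ\circ})$, which is invariant under tilting. By smoothness, both maps are surjective and their fibers are open polydiscs. So they induce isomorphisms on motivic cohomology. Hence $\alpha\xi$ is the pullback from $\Spd k$.

Both categories are generated by the image of $\sM$. In both, the endomorphism motive of the unit is $\one\oplus\one(-1)[-1]$, with the second summand given by the Kummer class of $p$. The functor $\alpha$ preserves this class, so it is an equivalence. Finally, the monoidal retractions of $\xi$ form the space ${\rm Map}_\sM(\one,\one(1)[1])$, which is contractible because $k^\times$ is torsion. So the two functors $\Psi$ agree.
\end{proof}

For $w\in W_{\Q_p}$, a power of the relative Frobenius gives $w^*\xi\simeq\xi$. By the uniqueness of retractions, this extends uniquely to $\Psi w^*\simeq\Psi$. Let $X$ be smooth and partially proper over $\breve E$, of pure dimension $d$, with a Weil descent datum. Then $\M_c(X):=\Psi f_!\one$ has an action of $W_E$ in the homotopy category of $\sM$, as well as the operator $N$.

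\begin{proposition}\label{real}
For every prime $\ell$, $H^ir_\ell\M_c(X)$ is the Weil-Deligne representation attached to $H^i_c(X_C,\Q_\ell)$, or to $H^i_{\hk,c}(X_C)$ if $\ell=p$. This is functorial for isomorphisms and for pullback along finite \'etale Galois covers.
\end{proposition}
\begin{proof}
Let $R_\ell$ be the covariant $\ell$-adic realization of $\RigDA(C)$, see \cite{BV}, or the overconvergent Hyodo-Kato realization, see \cite{BGV}. We take it with values in graded vector spaces. Compactly supported cohomology is the colimit over quasi-compact opens $U\subset X$, viewed as dagger spaces if $\ell=p$. So Poincar\'e duality (\cite{Hub}, \cite[Th. 5.34]{AGN}) and Lemma \ref{alpha} give
\begin{equation}\label{PD}
H^i_c(X_C)\simeq\colim_UH^{2d-i}(U_C)^\vee(-d)\simeq R^i_\ell(f_!\one).
\end{equation}
This is compatible with pushforward along finite \'etale maps. For a Galois cover, pushforward is surjective, and its composite with pullback is the sum over the Galois group. So \eqref{PD} is compatible with pullback as well.

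We have $R_\ell\xi=H^*r_\ell$. Let $\one\to\mathsf K\to\one(-1)$ be the Kummer motive of $p$, and let $\mathsf{Log}=\colim_n\Sym^n\mathsf K$. In terms of pairs $(\M,N)$, the algebra $\mathsf{Log}$ is the regular representation of the additive group. Hence $\mathsf{Log}\otimes\M\simeq\mathsf{Log}\otimes\xi\Psi\M$, monoidally in $\M$. It follows that a splitting of $R_\ell(\mathsf K)$ gives an isomorphism $R_\ell\simeq H^*r_\ell\Psi$. It also follows that monoidal transformations and derivations of $R_\ell$ are determined by their values on the image of $\xi$ and on $\mathsf K$.

Compare the action of $w$ (linearized, if $\ell=p$) with the motivic action. They agree on the image of $\xi$, where both are given by the relative Frobenius. So they differ by $\exp(t(w)N)$, where $t(w)$ can be read off on $\mathsf K$.

If $\ell\ne p$, then $t$ is the Kummer cocycle of $p$. The motivic action of inertia is smooth, because compact motives have potentially good reduction \cite{AGV}. This is Grothendieck's recipe.

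If $\ell=p$, take the splitting by slopes; then $t=0$. The Hyodo-Kato monodromy is a derivation that vanishes on the image of $\xi$ and not on $\mathsf K$, see \cite{BGV}. So it is a nonzero multiple of $N$. We absorb this constant in the trivialization of $r_p(\one(1))$.
\end{proof}

\section{Eisenstein series}\label{eis}
Let $G$ be quasi-split, with a Borel pair $(B_0,T)$. In this section, parabolic and Levi subgroups contain $T$. Suppose that every proper Levi subgroup has a normalization, and that:
\begin{enumerate}[leftmargin=*,label=(N\arabic*)]
\item these normalizations are Hecke stable and satisfy $n(s^\vee)=-n(s)$;
\item they are invariant under the relative Weyl group;
\item the constant term functors between these Levi subgroups preserve $\sD^0$.
\end{enumerate}

\begin{proposition}\label{geom}
Let $P,Q_0$ be proper parabolic subgroups, with Levi subgroups $M,L_0$. For $A\in\sD^0_M$ and $A'\in\sD^0_{L_0}$, the complex $\langle\Eis_PA,\Eis_{Q_0}A'\rangle$ is neutral.
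\end{proposition}
\begin{proof}
{\bf Step 1} ({\em Reduction to one relative position}). We may assume that $A$ and $A'$ are each supported on one stratum. The pairing is the compactly supported cohomology of $A\boxtimes A'$ on $\Bun_P\times_{\Bun_G}\Bun_{Q_0}$. This stack has a finite stratification by the generic relative position of the two reductions. The curve is geometrically connected over $\Q_p$, so only positions in the relative Weyl group occur. By (N2), we may conjugate $Q_0$ and consider only the position of the pair $(P,Q_0)$ itself.

Set $L=M\cap L_0$ and $\overline Q=P\cap L_0$. Let $Q\subset Q_0$ be the preimage of $\overline Q$. It is a parabolic subgroup with Levi subgroup $L$, and $P\cap Q=P\cap Q_0$. So on our stratum the $Q_0$-reduction has a canonical generic refinement to $Q$. Its Lie algebra is generically the image of a map $\sF\to{\rm ad}\,\sE$. Here $\sF$ comes from an equivariant vector bundle on the closure of the orbit in $G/P\times G/Q_0$, which we may take to be a representation of $G$ tensored with a line bundle. The slopes of $\sF$ are bounded on the support of $A\boxtimes A'$.

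By Lemma \ref{sat}, we get an exhaustive filtration by open substacks that is bounded below. Its strata are open and closed substacks of
$$Z:=\{(\sE,\sE_P,\sE_Q)\ \text{generically in the position of }(P,Q)\}.$$
Call a sheaf $B$ on $\Bun_Q$ \emph{good} if it is pulled back from a sheaf on $\Bun_{\overline Q}$ whose $!$-pushforward to $\Bun_L$ lies in $\sD^0_L$. The pullback of $A'$ is good by (N3). So it suffices to show that
$$I(A,B):=\rg_c(Z,A\boxtimes B)$$
is neutral for all $A\in\sD^0_M$ and all good $B$.

We use $\chi,\nu,m$ as in \eqref{extreme}. Suppose that $A$ and $B$ are supported in degrees $a$ and $a+\delta$, and call $\delta$ the \emph{defect}. Since $L\subset M$, the $Q$-orbit of the base point of $G/P$ is a Schubert cell. Its boundary is cut out, in its closure, by an extremal Pl\"ucker coordinate. On $Z$ this coordinate gives a map $\chi(\sE_P)\to\chi(\sE_Q)$ that vanishes exactly where the relative position degenerates. In particular, $I(A,B)=0$ for $\delta<0$. We argue by induction on $\delta$.

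\smallskip
{\bf Step 2} ({\em Defect zero}). In defect zero, $Z$ is $\Bun_{P\cap Q}$. The map
$$P\cap Q\to(M\cap Q)\times_L\overline Q$$
is surjective. Its kernel is filtered by vector groups on which $P\cap Q$ acts through $L$. By Lemma \ref{unip}, $I(A,B)$ is the pairing on $\Bun_L$ of $\CT_{M\cap Q}A$ with an object of $\sD_L^0$, twisted by an invertible sheaf that preserves blocks and charges. It is neutral by (N1) and (N3).

\smallskip
{\bf Step 3} ({\em Positive defect}). Let $Y$ classify the following data:
\begin{itemize}[leftmargin=*]
\item a point $x\in\Div^1$, and a modification $\sE$ of $\sE'$ of type $\nu$ at $x$;
\item a reduction $\sE_P$ of degree $a+m$ and a reduction $\sE'_Q$ of degree $a+\delta$, generically in the position of $(P,Q)$.
\end{itemize}
On $Y$, consider the sheaf $\Phi=A(\sE_M(-\nu x))\otimes B(\sE'_Q)$. Its first factor comes from $\sD^0_M\otimes\sW$, being a Hecke translate of $A$.

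By Lemma \ref{sat}, $Y$ has two finite stratifications: by the degree of the induced reduction $\sE'_P$, and by the degree of $\sE_Q$. By \eqref{extreme},
$$\deg\sE'_P\geq a,\qquad\deg\sE_Q\le a+\delta+m.$$
Let $Y_P$ and $Y_Q$ be the strata where the respective equalities hold.

Any other stratum of the first kind maps, via $\sE'$, to a part of $Z\times\Div^1$ of defect less than $\delta$. The same holds, via $\sE$, for any other stratum of the second kind. By Lemma \ref{kernels}, the pushforward of $\Phi$ is the product of an object of $\sD_M^0\otimes\sW$ with $B$ in the first case, and with a summand of some $\T^x_{\sK,Q}B$ in the second. The first factor is a colimit of sheaves $A_1\boxtimes F_1$, with $A_1\in\sD_M^0$ and $F_1\in\sW$. The pushforwards along $\Div^1$ of $F_1\otimes B$ and of $F_1\otimes\T^x_{\sK,Q}B$ are good. For the latter, apply the first formula of Lemma \ref{kernels} to $Q\to\overline Q$, the second to $\overline Q\to L$, and then (N1).

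By induction, all these strata contribute neutral complexes, also after twisting $\Phi$ by $\LL$. Excision thus identifies the parts of nonzero charge:
\begin{equation}\label{two}
\rg_c(Y_P,\Phi)_{\neq0}\simeq\rg_c(Y,\Phi)_{\ne0}\simeq\rg_c(Y_Q,\Phi)_{\neq0},
\end{equation}
compatibly with cup products by Chern classes on $Y$.

Consider the line bundle $\sL=\chi(F)^{-1}\otimes\chi(\sE'_Q)|_x$, where $F$ is the $P$-reduction of $\sE'|_x$ given by the modification. By the case of equality in \eqref{extreme}, $\sL$ is trivial on $Y_Q$. So $c_1(\sL)$ acts by zero on \eqref{two}. On the other hand, $Y_P$ is the part of $Z\times\Div^1$ of degrees $(a,a+\delta)$. There $\Phi=A\boxtimes B$, and $\sL$ is the fiber at $x$ of a line bundle of degree $\delta$. By Lemma \ref{chern}(1), the composite
$$I(A,B)\to\rg_c(Y_P,\Phi)\xrightarrow{c_1(\sL)}\rg_c(Y_P,\Phi\otimes\LL)[2]\xrightarrow{\rm trace}I(A,B)$$
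is multiplication by $\pm\delta\neq0$. Hence $I(A,B)_{\neq0}=0$.
\end{proof}

\section{Supercuspidal Hecke orbits}\label{cusp}
In this section $G$ is semisimple, simply connected, and of minuscule type. Irreducible supercuspidal representations of $G(\Q_p)$ are then projective. We view them in $\sD_G$ via $i_{1!}$. We write $\Hom^*$ for morphisms of all degrees and charges.

\begin{proposition}\label{orbit}
Fix a set of irreducible supercuspidal representations. Let $\sC\subset\sD_G$ consist of the direct sums of their shifts in degree and charge. If $\sC$ is stable under Hecke operators, then $\Hom^*(\rho,\T_V\rho)$ is neutral for every $\rho$ in the set and every $V\in\Rep\hG$.
\end{proposition}

\subsection{A commutation relation}
Consider the factorizations $\sE_0\dashrightarrow\sE_1\dashrightarrow\sE_2$ of a modification at $y$, where $\sE_1$ is a $G_{\rm ad}$-bundle and the two steps have types $\mu'$ and $-\mu'$. Here $\mu'$ runs over all minuscule classes of $G_{\rm ad}$. The space of such factorizations is an iterated bundle of flag varieties over the stack of $\sE_0$. The pushforward of its constant sheaf, shifted by the dimension, is a Satake sheaf $\sS_W$ with
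$$W=\textstyle\bigoplus_{\mu'}V_{\mu'}\otimes V_{\mu'}^\vee.$$
The Chern class of the canonical bundle of the first flag variety gives a map $c:\sS_W\to\sS_W\otimes\LL[2]$.

Let $\sS_U$ be a Satake sheaf with leg $x$. Over $\Div^1_x\times\Div^1_y$, both $\sS_U\star\sS_W$ and $\sS_W\star\sS_U$ are the fusion product $\sS$. So $c$ induces two maps $\sS\to\sS\otimes\LL_y[2]$. Let $i$ be the inclusion of the diagonal. The canonical section of $\sO(x)|_y$ lifts $[\Delta]$ to a map ${\rm cl}:i_*\one\to\LL_y[2]$.

\begin{lemma}\label{comm}
There is $\Omega\in\End(i^*\sS)\subset\End_{\hG}(U\otimes W)$ such that the difference of the two maps is
$$\sS\to i_*i^*\sS\xrightarrow{\Omega}i_*i^*\sS\xrightarrow{\rm cl}\sS\otimes\LL_y[2].$$
If $U=W$ and $\zeta\in{\rm Lie}\,\hG$ is the derivative of a nontrivial cocharacter, then $\tr((\zeta\otimes\zeta)\Omega)\neq0$.
\end{lemma}
\begin{proof}
The map $\one\to i^!\LL_y[2]$ adjoint to ${\rm cl}$ is an isomorphism. Indeed, by (S1) it is a scalar over $\Spd C$, and $[\Delta]\ne0$. Since $\sS$ is universally locally acyclic, we get $i^!(\sS\otimes\LL_y[2])=i^*\sS$. Off the diagonal, the two convolution spaces are identified together with their line bundles. So the difference is canonically null there, and this defines $\Omega$.

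This construction is \'etale local near the diagonal, so we may compute $\Omega$ for the split form of $G$. Trivialize the first bundle and integrate along the semi-infinite orbits. This turns $\sS$ into $U\otimes W$, decomposed according to pairs of weights $(\omega,\omega')$. The diagonal blocks of our difference become the diagonal blocks of $\Omega$, multiplied by $[\Delta]$.

Take $U=W$. Each of the two convolution spaces is paved by affine cells, which record the change of the induced Borel reduction at every step. The cells filter the weight spaces, and the Chern class respects this filtration. Consider a cell of weight $\omega$ at $x$ and with steps $\omega_1,-\omega_2$ at $y$, so that $\omega'=\omega_1-\omega_2$. Set $(\omega_1,\omega):=\sum_\alpha\langle\alpha,\omega_1\rangle\langle\alpha,\omega\rangle$, where $\alpha$ runs over all roots. On the cell, our line bundle is obtained by applying the character $\pm\frac12(\omega_1,\cdot)$ to the fiber at $y$ of the $T$-bundle about to be modified there. That $T$-bundle is trivial in one order and is $\sO(\omega x)$ in the other. So the two Chern classes differ by $\pm\frac12(\omega_1,\omega)[\Delta]$, with a sign independent of the cell.

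We may conjugate $\zeta$ into the dual torus. Set
$$\zeta'=\sum_{\mu'}\dim V_{\mu'}\sum_{\omega_1}\langle\zeta,\omega_1\rangle\,\omega_1,$$
where $\omega_1$ runs over the weights of $V_{\mu'}$. These weights sum to zero, so summing over all cells gives
$$\tr((\zeta\otimes\zeta)\Omega)=\pm\tfrac12\sum\langle\zeta,\omega\rangle\langle\zeta,\omega_1-\omega_2\rangle(\omega_1,\omega)=\pm(\zeta',\zeta').$$
Every simple factor has a nontrivial minuscule class, so $\langle\zeta,\zeta'\rangle>0$. Hence the trace is nonzero.
\end{proof}

\subsection{Proof of Proposition \ref{orbit}}
{\bf Step 1} ({\em An algebra with a $\hG$-action}). Let $\sA=\Hom^*(\rho,\T_{\sO(\hG)}\rho)$. It is an associative bigraded algebra with an action of $\hG$, and
$$\Hom^*(\T_V\rho,\T_{V'}\rho)=(\sA\otimes\Hom(V,V'))^{\hG}.$$
These spaces are finite-dimensional, since $\T_V\rho$ is compact. Composition is matrix multiplication, and the functor $\T_U$ acts as $1_U\otimes(-)$.

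The category $\sC$ is semisimple and $\Hom^*(\rho,\rho)=\Lambda$. So every nonzero element of $\Hom^*(\rho,\T_V\rho)$, homogeneous or not, has a left inverse. Therefore
\begin{equation}\label{simple}
\text{every nonzero $\hG$-stable subspace of $\sA$ generates $\sA$ as a left ideal.}
\end{equation}
For the same reason, the set of charges of $\sA$ is closed under addition. It suffices to show that this set is finite.

\smallskip
{\bf Step 2} ({\em The relation in coordinates}). For a simple object $\rho'$ of $\sC$, the object $\T_W^y\rho'$ is a finite sum of simple objects tensored with complexes of Weil-Deligne representations. The same holds for $\T^x_U\rho'$. On the leg $y$, retain only the action of $\Lambda[N]$. On the leg $x$, retain only the action of $\Lambda[\sigma]$, where $\sigma$ is a Frobenius element. Both rings are hereditary, so we may identify each of these complexes with its cohomology.

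The map $c$ is then represented by a cochain $e+\kappa\beta$. Here $e$ and $\beta$ are natural endomorphisms of $\T_W$, on the graded homotopy category of $\sC$, of degrees $2$ and $1$. Both $\T^x_U\T^y_W\rho$ and $\T^y_W\T^x_U\rho$ become $\T_{U\otimes W}\rho$, with zero differential and with the operators $\sigma=\sigma_U\otimes1$ and $N=1\otimes N_W$. Morphisms between them are computed by the $\hG$-invariants of the Koszul algebra
$$\sA\otimes\End(U\otimes W)\otimes\textstyle\bigwedge(u,\kappa),\qquad d=[u\sigma+\kappa N,-].$$
The commutativity constraint is a cocycle $R\equiv1$ modulo $(u,\kappa)$.

Write $e,\beta$ for $1\otimes e_\rho,1\otimes\beta_\rho$, and write $e',\beta'$ for the values of the natural transformations at $\T_U\rho$. We claim that
\begin{equation}\label{rel}
(e'+\kappa\beta')R-R(e+\kappa\beta)=u\kappa\,\Gamma+dh
\end{equation}
for some $\Gamma$ and $h$, and that
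\begin{equation}\label{top}
\Theta(\sigma^{-1}\Gamma)=\pm\Theta(\Omega)
\end{equation}
for every linear form $\Theta$ on $\End^0(\T_{U\otimes W}\rho)$ that is invariant under both Weil-Deligne groups.

Indeed, let $\sG$ be the endomorphism complex of $\T^x_U\T^y_W\rho$ relative to $\Div^1\times\Div^1$. By Lemma \ref{comm}, the left side of \eqref{rel} represents the image of $\Omega$ under the Gysin map $H^0(\Div^1,i^*\sG)\to H^2(\Div^1\times\Div^1,\sG\otimes\LL_y)$. This map is natural in $\sG$, and $\Omega$ lifts to $\tau_{\le0}\sG$. The Koszul complex has length two, so the resulting class has only a $u\kappa$-component. This is \eqref{rel}. By naturality, $\Theta$ sends the class to $\Theta(\Omega)[\Delta]$, and $[\Delta]$ restricts to $\pm u\kappa$ by Lemma \ref{chern}(2). This is \eqref{top}; the factor $\sigma^{-1}$ converts $[\sigma,-]$ into the differential of group cohomology.

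The constant term and the $\kappa$-term of \eqref{rel} give
\begin{equation}\label{low}
e'=e,\qquad\beta'-\beta\in[e,\sA\otimes\End(U\otimes W)]+[N,\sA\otimes\End(U\otimes W)].
\end{equation}

\smallskip
{\bf Step 3} ({\em Passing to a fiber}). Suppose that a natural endomorphism of $\T_W$ has even degree, and that its value at each $\T_U\rho$ is $1_U$ tensored with its value at $\rho$. Naturality for the maps $\rho\to\T_U\rho$ then shows that its matrix entries are central in $\sA$. This applies to $e$ by \eqref{low}. It applies to $N$ and to all $\gamma\in W_{\Q_p}$ because the commutativity constraint is defined over $\Div^1\times\Div^1$. Let $Z\subset\sA$ be the subalgebra generated by the entries of all these matrices. It is finitely generated, central, $\hG$-stable, even, and neutral.

As $\sA$ has countable dimension over $\Lambda$, the algebra $Z$ acts by a character on any simple $\sA$-module. So there is a maximal ideal $\mathfrak m\subset Z$ with $\overline\sA:=\sA/\mathfrak m\sA\neq0$. This quotient retains the gradings by charge and by parity. Modulo $\mathfrak m$, the matrices $e,N,\gamma$ have scalar entries, and the stabilizer $\Sigma\subset\hG$ of $\mathfrak m$ commutes with them.

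By \eqref{simple}, the ideal of the orbit $\hG/\Sigma\subset{\rm Spec}\,Z$ is zero, so this orbit is open. Again by \eqref{simple}, the ideal of its complement generates $\sA$, so the local cohomology of $\sA$ along the complement vanishes. Hence
$$\sA=\Ind_\Sigma^{\hG}\overline\sA.$$
Since $\hG/\Sigma$ is quasi-affine, induction kills no nonzero representation of $\Sigma$. By \eqref{simple}, $\overline\sA$ therefore has no nonzero $\Sigma$-stable nilpotent ideal. A finite-dimensional space of odd supercentral elements generates a nilpotent ideal. So \emph{odd supercentral elements of $\overline\sA$ vanish}.

From now on we work modulo $\mathfrak m$. Let $\eta\in\End(W)$ commute with $e$ and $N$. By \eqref{low}, the partial traces over $W$ satisfy $\tr_W(\eta\beta')=\tr_W(\eta\beta)$. By naturality of $\beta$, the odd element $\tr(\eta\beta_\rho)$ is then supercentral, hence zero. The orthogonal complement of the space of such $\eta$, for the trace form, is $[e,\End W]+[N,\End W]$. So, taking $U=W$ and using \eqref{low} once more, we can write
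$$\beta=[e,z_1]+[N,z_2],\qquad\beta'=[e,z_1']+[N,z_2'],$$
with odd matrices $z_j,z_j'$. The $z_j$ act on the second factor only, so they commute with $\sigma$. The semisimple algebra $\End^0(\T_W\rho)$ acts on the first factor, contains $\sigma$, and commutes with $\beta'$, $e$, and $N$. Averaging by a separability idempotent of this algebra, we may assume that the $z_j'$ also commute with $\sigma$.

\smallskip
{\bf Step 4} ({\em The stabilizer contains no torus}). The elements $g=1+\kappa z_1$ and $g'=1+\kappa z'_1$ are invertible cocycles, and
$$e+\kappa\beta=g^{-1}eg+dz_2,\qquad e+\kappa\beta'=g'^{-1}eg'+dz'_2.$$
So \eqref{rel} says that $u\kappa\Gamma$ is cohomologous to $[e,g'Rg^{-1}]$. Hence $\Gamma$ is a sum of commutators with $e$, $N$, and $\sigma$.

Suppose that $\Sigma$ has a nontrivial cocharacter, with derivative $\zeta$. The $\overline\sA$-valued form $\Theta=\tr((\zeta\otimes\zeta)\,\cdot)$ is invariant under both Weil-Deligne groups. Since $(\zeta\otimes\zeta)\sigma^{-1}$ commutes with $e,N,\sigma$, we have $\Theta(\sigma^{-1}\Gamma)=0$. By \eqref{top}, this contradicts Lemma \ref{comm}.

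So $\Sigma^\circ$ is unipotent, and $\Sigma$ has only finitely many irreducible representations. Choose one $V\in\Rep\hG$ whose tensor product with each of them has nonzero $\Sigma$-invariants. Then every charge of $\sA$ occurs in $(\overline\sA\otimes V)^\Sigma=(\sA\otimes V)^{\hG}$. This space is finite-dimensional, so there are finitely many charges.\qed

\section{Rigidity}
We now combine the two previous sections.

\subsection{Quasi-split groups}
We begin with a remark on twists. Let $D=G/G_{\rm der}$. A smooth representation of $D(\Q_p)$ gives a sheaf on every component of $\Bun_D$, hence a sheaf on $\Bun_G$. Tensoring with it commutes with $\Eis_P$. It also commutes with $\T_V$, because a modification over $\Spd C$ changes the $D$-bundle by a translation.

Let $\mathsf R$ be the sheaf given by $\Lambda[D(\Q_p)/D(\Q_p)^1]$. Tensoring with $\mathsf R$ preserves blocks and charges. Let $s$ be a supercuspidal block of $J=G_b(\Q_p)$, with $b$ basic. Restrictions to $J^1$ of representations in $s$ are semisimple and projective. Hence:
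\begin{equation}\label{twist}
\text{if $A_s\ne0$ in charge $w$, then $(A\otimes\mathsf R)_s$ has a shift of $\Pi_s$ as a summand in charge $w$.}
\end{equation}

\begin{theorem}\label{qs}
A quasi-split group of minuscule type has a Hecke stable normalization.
\end{theorem}
\begin{proof}
We construct normalizations satisfying (N1)--(N3) for all Levi subgroups containing $T$, by induction on the semisimple rank. Write $G$ for the subgroup being treated. Let $\mathfrak E$ be the class of objects $\Eis_PA$, with $P$ proper and $A\in\sD^0_M$. It is stable under $\otimes\,\mathsf R$. By Lemma \ref{kernels}, the localizing subcategory that it generates is Hecke stable. By Proposition \ref{geom}, $\langle\mathfrak E,\mathfrak E\rangle$ is neutral.

\smallskip
{\bf Step 1} ({\em Induced blocks}). Call a block $s$ of $G_b(\Q_p)$ \emph{induced} unless $b$ is basic and $s$ is supercuspidal. For such $s$, choose a parabolic subgroup of $G_b$ from which $\Pi_s$ is induced from a supercuspidal block. Together with the Harder-Narasimhan filtration, it defines a reduction of $\sE_b$ to a proper parabolic subgroup $P$ of $G$. The Levi bundle is semistable, and the Lie algebra of the unipotent radical has slopes $\geq0$. So all $P$-bundles over this Levi bundle split, and on this stratum $\Eis_P$ is parabolic induction followed by $i_{b!}$.

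Thus $\Pi_s$, placed in a suitable charge $n(s)$, lies in $\mathfrak E$. By \eqref{pair}, $A_{s^\vee}$ has charge $-n(s)$ for every $A\in\mathfrak E$. Hence $n(s)$ is well defined and $n(s^\vee)=-n(s)$.

\smallskip
{\bf Step 2} ({\em Cuspidal blocks}). Call $s$ \emph{cuspidal} if $A_{s^\vee}=0$ for all $A\in\mathfrak E$. Cuspidal blocks are not induced. Let $\sD_c$ consist of the objects that have only cuspidal components. By Step 1 and \eqref{twist}, $\sD_c$ is the orthogonal of $\mathfrak E$ for the pairing, so it is Hecke stable. Basic strata are open, so the right orthogonal $\sD_{nc}$ of $\sD_c$ consists of the objects with no cuspidal component. It is Hecke stable by adjunction.

We claim that every $\Eis_PA$ with $P$ proper lies in $\sD_{nc}$. If $A$ is supported in positive degree, then $\Eis_PA$ is supported on non-semistable bundles, and the claim is clear. Now let $A$ be supported in degree $a$, and assume the claim in larger degrees. Let $A'$ be the translate of $A$ by $\nu$, which has degree $a+m$. Apply to $\Eis_PA'$ the Hecke operator of the Schubert cell in \eqref{extreme}. By Lemma \ref{kernels}, the result is filtered by $\Eis_PA$ and by Eisenstein series of degrees greater than $a$. The claim follows by descending induction. In particular, $s$ is cuspidal if and only if $s^\vee$ is.

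\smallskip
{\bf Step 3} ({\em The remaining blocks}). Let $A,A'\in\mathfrak E$. By Step 1, the induced blocks make a neutral contribution to $\langle A,A'\rangle$. So the direct sum of the $\langle A_s,A'_{s^\vee}\rangle$, over the blocks $s$ that are not induced, is neutral.

Let $s$ be neither induced nor cuspidal. By Step 2, both $s$ and $s^\vee$ occur in $\mathfrak E$. Replace $A$ by $A\otimes\mathsf R$ and use \eqref{pair} and \eqref{twist}. We find that every charge of $A_s$ is opposite to every charge of $A'_{s^\vee}$. So all $A_s$, for $A\in\mathfrak E$, have one charge $n(s)$, and $n(s^\vee)=-n(s)$.

The localizing subcategory generated by $\mathfrak E$ contains the normalized $\Pi_s$ for induced $s$. By excision and \eqref{twist}, it contains them for all non-cuspidal $s$. So it is the normalized part of $\sD_{nc}$, which is therefore Hecke stable.

\smallskip
{\bf Step 4} ({\em Normalizing the cuspidal blocks}). On $\sD_c$, each $\T_V$ is a sum of components that go from a block $s$ to a block $s'$ and shift the charge by some $w$. For each nonzero component, draw an edge $s\to s'$ with label $w$. By adjunction, there is an opposite edge with label $-w$. We need a function $n$ with $n(s')-n(s)=w$ on all edges. It exists if every loop has total label $0$.

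The components commute with $\otimes\,\mathsf R$, so by \eqref{twist} the nonzero ones are conservative. Hence a loop of total label $w$ gives an edge $s\to s$ with label $w$, for some irreducible $V$. The central character of $V$ is trivial in the Galois coinvariants of $\pi_1(G)$. By the Weil group action, the Galois conjugates of $V$ give the same edge. Their tensor product has trivial central character. So, after multiplying $w$ by a positive integer, we may assume that $V$ factors through $\hG_{\rm ad}$.

Let $b$ be the stratum of $s$, and let $G'$ be the simply connected cover of the derived group of $G_b$. Pullback along $\Bun_{G'}\to\Bun_{G_b}\simeq\Bun_G$ commutes with $\T_V$ for $V\in\Rep\hG_{\rm ad}$. The preimage of the stratum $b$ is the trivial stratum. So Proposition \ref{orbit} applies to the irreducible constituents of the restrictions to $G'(\Q_p)$ of the cuspidal blocks of $G_b(\Q_p)$. Only finitely many constituents come from $s$. Iterating our edge, we therefore find one of them, $\rho$, and $j\geq1$, such that $\rho$ occurs in $\T_{V^{\otimes j}}\rho$ with charge $jw$. Thus $w=0$.

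Consider all Levi subgroups of the given rank at once. The admissible functions $n$ on their cuspidal blocks form a nonempty affine space over $\Q$. The relative Weyl group acts on it, and so does the involution $n\mapsto-n((\cdot)^\vee)$, by transposition. Averaging, we get a fixed point. On the other blocks $n$ is canonical. This gives (N1) and (N2). Eisenstein series preserve $\sD^0$ by construction, so constant terms preserve it by \eqref{pair}. This is (N3).
\end{proof}

\subsection{General groups}
\begin{corollary}\label{general}
Let $G$ be of minuscule type, let $s,s'$ be blocks of $\Bun_G$, and let $\mu$ be a cocharacter. Then $(\T_{V_\mu}\Pi_s)_{s'}$ has at most one charge.
\end{corollary}
\begin{proof}
Embed $G$ into a group $G'$ with the same derived group and with connected center. Then $G'$ is the twist of its quasi-split inner form by a basic element. So the two groups have the same stack of bundles and the same Hecke operators \cite[III.4]{FS}. By Theorem \ref{qs}, $G'$ has a Hecke stable normalization $n$.

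Set $D=G'/G$. The following facts result from Clifford theory \cite[Sec. 2]{Tad}, applied to supercuspidal supports. The blocks of $G'_b(\Q_p)$ whose restriction meets a given block $s$ form a single orbit under twisting by characters of $D(\Q_p)$. For each such block $\tilde s$, the $s$-component of the restriction of $\Pi_{\tilde s}$ is a projective generator of $s$.

Pullback along $\Bun_G\to\Bun_{G'}$ commutes with $\T_{V_\mu}$. So the charges in question have the form $n(\tilde s')-n(\tilde s)$, where $\tilde s'$ lies over $s'$ and occurs in $\T_{V_\mu}\Pi_{\tilde s}$. Let $\tilde s'$ and $\psi\tilde s'$ be two such blocks, with $\psi$ a character of $D(\Q_p)$. The maximal compact subgroup of the center of $G'(\Q_p)$ acts on both as it does on $\tilde s$. So a power of $\psi$ is unramified, and $\psi$ permutes the blocks with finite order.

Join two blocks of $\Bun_{G'}$ when a Hecke operator links them. Twisting commutes with Hecke operators, so $n(\psi\,\cdot)-n(\cdot)$ is constant on each connected component of this graph. The component of $\tilde s'$ is preserved by $\psi$, which has finite order on it. So the constant is zero there, and $n(\psi\tilde s')=n(\tilde s')$.
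\end{proof}

\section{Cohomology of local Shimura varieties}
We now prove the statements of the introduction. Set $\M_\infty=\colim_K\M_c(\Sh_K)$. The space $\Sh_K$ is a fiber of the Hecke correspondence of the minuscule class $\mu$, see \cite[IX.3]{FS}. So base change gives, up to a shift, a Tate twist, and the sign convention for $\mu$,
$$\M_\infty\simeq\Psi\,i_b^*\,\T_{V_\mu}\,i_{1!}\,\mathcal C_c^\infty(G(\Q_p),\Lambda),$$
where the Hecke operator is now taken in $D_\mot$ over $\Spd C$. The Bernstein decompositions of the two groups give $\M_\infty=\bigoplus_{s,s'}\M_{s,s'}$. This decomposition is preserved by both groups, by $W_E$, and by $N$.

\begin{proof}[Proof of Theorem \ref{rigid}]
Simple factors of type $G_2,F_4,E_8$ are both simply connected and adjoint. So they form a direct factor $G''$ of $G$, on which $\mu$ and $b$ are trivial. This factor only tensors $\M_\infty$ with $\mathcal C_c^\infty(G''(\Q_p),\Lambda)$. We may therefore assume that $G$ is of minuscule type. By Corollary \ref{general}, $r_\lambda(\M_{s,s'})$ has at most one charge, for every linear form $\lambda$ on $\Xi$. Hence $\M_{s,s'}$ has a single class.
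\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\theta$ be the class of $\M_{s,s'}$. For $K$ pro-$p$, the motive $\M_c(\Sh_K)$ is compact as a smooth $G_b(\Q_p)$-representation in $\sM$, by (S3) and (S4). Compact motives are built from Chow motives, so $\M_c(\Sh_K)$ and its summands are of finite type. Thus $\M_{s,s'}\in\sM_\theta$.

Proposition \ref{change} gives an isomorphism $H^ir_p\M_{s,s'}\simeq H^ir_\ell\M_{s,s'}$. It commutes with all endomorphisms of $\M_{s,s'}$ and with all maps $\M_{s,s'}\to\M_{s,s'}(-1)$. In particular, it commutes with $G(\Q_p)\times G_b(\Q_p)\times W_E$ and with $N$. We conclude by summing over $(s,s')$ and applying Proposition \ref{real}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Claim (1) follows from Theorem \ref{main} and the Hyodo-Kato isomorphism \cite{AGN}.

For claim (2), we may assume that $K$ is pro-$p$. Then $r_p\M_c(\Sh_K)$ is a compact complex of smooth $G_b(\Q_p)$-representations. Its cohomology is finitely generated, since the category of smooth representations is locally noetherian. Finite generation descends from $\Lambda$ to $\breve C$ and to $C$.

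For claim (3), let $f_\infty$ be the structure map of the diamond $\varprojlim_K\Sh_{K,C}$. Then $\colim_Kf_{K!}\one=f_{\infty!}\one$. By \eqref{PD}, the Hyodo-Kato cohomology of the tower is $R_p(f_{\infty!}\one)$. It thus depends only on the diamond at infinite level over $\breve E$, which is the same for dual towers \cite[Cor. 23.3.2]{SW}.
\end{proof}

\begin{remark}
For the Lubin-Tate tower, $G_b(\Q_p)$ is the multiplicative group of a division algebra, which is compact modulo $\varpi^\Z$. By claim (2), each finite level of the quotient tower by $\varpi^\Z$ has finite-dimensional compactly supported cohomology. With claim (3), this proves the admissibility in \cite[Th. 1.1]{DN} without using global Shimura varieties.
\end{remark}

\begin{thebibliography}{ABLRS}
\bibitem[AGN]{AGN} P. Achinger, S. Gilles, W. Nizio{\l}, \emph{Compactly supported $p$-adic pro-\'etale cohomology of analytic varieties}, arXiv:2501.13651.
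\bibitem[AK]{AK} Y. Andr\'e, B. Kahn, \emph{Nilpotence, radicaux et structures mono\"{\i}dales} (with an appendix by P. O'Sullivan), Rend. Sem. Mat. Univ. Padova 108 (2002).
\bibitem[ABLRS]{ABLRS} J. Ansch\"utz, G. Bosco, A.-C. Le Bras, J. E. Rodr\'iguez Camargo, P. Scholze, \emph{Analytic de Rham stacks of Fargues-Fontaine curves}, arXiv:2510.15196.
\bibitem[Aok]{Aok} K. Aoki, \emph{The weight complex functor is symmetric monoidal}, Adv. Math. 368 (2020).
\bibitem[AGV]{AGV} J. Ayoub, M. Gallauer, A. Vezzani, \emph{The six-functor formalism for rigid analytic motives}, Forum Math. Sigma 10 (2022).
\bibitem[BV]{BV} F. Bambozzi, A. Vezzani, \emph{Rigidity for rigid analytic motives}, arXiv:1810.04968.
\bibitem[BGV]{BGV} F. Binda, M. Gallauer, A. Vezzani, \emph{Motivic monodromy and $p$-adic cohomology theories}, arXiv:2306.05099.
\bibitem[Bon]{Bon} M. Bondarko, \emph{$\Z[1/p]$-motivic resolution of singularities}, Compos. Math. 147 (2011).
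\bibitem[BG]{BG} A. Braverman, D. Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. 150 (2002).
\bibitem[CDN]{CDN} P. Colmez, G. Dospinescu, W. Nizio{\l}, \emph{Cohomologie $p$-adique de la tour de Drinfeld: le cas de la dimension 1}, J. Amer. Math. Soc. 33 (2020).
\bibitem[Dat]{Dat} J.-F. Dat, \emph{Op\'erateur de Lefschetz sur les tours de Drinfeld et Lubin-Tate}, Compos. Math. 148 (2012).
\bibitem[DN]{DN} G. Dospinescu, W. Nizio{\l}, \emph{On de Rham flip-flopping in dual towers}, arXiv:2603.07869.
\bibitem[DR]{DR} G. Dospinescu, J. E. Rodr\'iguez Camargo, \emph{A Jacquet-Langlands functor for $p$-adic locally analytic representations}, preprint, 2024.
\bibitem[FS]{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem[FYZ]{FYZ} T. Feng, Z. Yun, W. Zhang, \emph{Arithmetic volumes of moduli stacks of shtukas}, preprint.
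\bibitem[Ham]{Ham} L. Hamann, \emph{Geometric Eisenstein series, intertwining operators, and Shahidi's constant term formula}, preprint, 2022.
\bibitem[HHS]{HHS} L. Hamann, D. Hansen, P. Scholze, \emph{Geometric Eisenstein series I: finiteness theorems}, preprint, 2024.
\bibitem[HI]{HI} L. Hamann, N. Imai, \emph{Dualizing complexes on the moduli of parabolic bundles}, arXiv:2401.06342.
\bibitem[Hub]{Hub} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996; \emph{A comparison theorem for $\ell$-adic cohomology}, Compos. Math. 112 (1998).
\bibitem[Jan]{Jan} U. Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. 107 (1992).
\bibitem[KM]{KM} N. Katz, W. Messing, \emph{Some consequences of the Riemann hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).
\bibitem[Lus]{Lus} G. Lusztig, \emph{Cuspidal local systems and graded Hecke algebras I}, Publ. Math. IH\'ES 67 (1988).
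\bibitem[Mie]{Mie} Y. Mieda, \emph{On $\ell$-independence for the \'etale cohomology of rigid spaces over local fields}, Compos. Math. 143 (2007).
\bibitem[NP]{NP} B. C. Ng\^o, P. Polo, \emph{R\'esolutions de Demazure affines et formule de Casselman-Shalika g\'eom\'etrique}, J. Algebraic Geom. 10 (2001).
\bibitem[Ren]{Ren} D. Renard, \emph{Repr\'esentations des groupes r\'eductifs $p$-adiques}, Cours Sp\'ecialis\'es 17, SMF, 2010.
\bibitem[Sc1]{S1} P. Scholze, \emph{Berkovich motives}, arXiv:2412.03382.
\bibitem[Sc2]{S2} P. Scholze, \emph{Geometrization of the local Langlands correspondence, motivically}, arXiv:2501.07944.
\bibitem[SW]{SW} P. Scholze, J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Studies 207, 2020.
\bibitem[Tad]{Tad} M. Tadi\'c, \emph{Notes on representations of non-archimedean ${\rm SL}(n)$}, Pacific J. Math. 152 (1992).
\bibitem[Wu]{Wu} X. Wu, \emph{$\ell$-Independence, slopes, and weights of $\ell$-adic cohomology groups of rigid spaces}, arXiv:2610.17852.
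\end{thebibliography}
\end{document}
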